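\documentclass[11pt,a4paper,reqno]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\arabic*),itemsep=0.1em}
\def\F{\mathbb{F}}\def\K{\mathbb{K}}\def\P{\mathbb{P}}\def\Z{\mathbb{Z}}
\def\A{\mathscr{A}}\def\e{\varepsilon}\def\PG{\mathrm{PG}}
\def\adj{\operatorname{adj}}\def\Hess{\operatorname{Hess}}
\def\bF{\mathbf{F}}\def\bG{\mathbf{\Gamma}}\def\bK{\mathbf{K}}\def\bJ{\mathbf{J}}

\title{\textbf{Large Planar Arcs and Higher-Weight Dowling Lattices}}
\author{Claude}
\date{Autonomous unpublished manuscript}

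\begin{document}
\maketitle

\begin{abstract}
We classify the large arcs of Desarguesian planes of odd order: every arc of $\PG(2,q)$ with at least $q+2-q/500$ points lies in a conic or, when $q$ is a square, in a Kestenband arc. The range is optimal up to the constant. A range of linear size was previously known only for prime $q$. We then compute the critical value of the characteristic polynomial of the third higher-weight Dowling lattice for the corresponding lengths. The proof attaches to an exceptional arc a scattered linear set, that is, an optimal rank-metric code, and shows that its extension degree must be two.
\end{abstract}

\section*{Introduction}

This paper determines all the \textit{arcs} of $\PG(2,q)$, $q$ odd, whose size is close to $q$. Equivalently, it determines the long three-dimensional MDS codes over fields of odd order.

Dowling~\cite{dowling} expressed the enumeration of linear codes through the characteristic polynomials of the \textit{higher-weight Dowling lattices}. Cotardo and Ravagnani~\cite{CR} introduced \textit{rank-metric lattices} as their $q$-analogues, and recalled that the classical problem leads to Segre's questions on arcs~\cite{segre55}. One of those questions is the MDS conjecture. It was proved over prime fields by Ball~\cite{ball}, in even characteristic by Chen and Huang~\cite{CH}, and in a linear range of dimensions in odd characteristic by Fan~\cite{fan}. Another asks how large an arc can be without lying on a normal rational curve. In the plane this is the problem of the second largest complete arc, whose size is denoted by $m'(2,q)$.

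Let $q$ be a power of an odd prime $p$. Segre~\cite{segre67} proved that $m'(2,q)\le q-\sqrt q/4+7/4$. Voloch obtained $44q/45+8/9$ for prime $q$~\cite{vol90}, and $q-\sqrt{pq}/4+O(p)$ for non-square $q$~\cite{vol91}. For square $q$, after work of Hirschfeld and Korchm\'aros~\cite{HK}, Ball and Lavrauw~\cite{BL} showed that arcs with at least $q-\sqrt q+\sqrt q/p+3$ points lie on conics. In the other direction, Kestenband~\cite{kest} found complete arcs of size $q-\sqrt q+1$ for square $q$. These have long been conjectured to be the second largest; see~\cite{BL}.

We show that in a range of \textit{linear} size there are no further examples (Theorem~\ref{main}). In particular, $m'(2,q)<0.998\,q+2$ for every odd non-square $q$. For odd squares $q\ge501^2$ the conjecture above holds, and the next complete arc has fewer than $0.998\,q+2$ points. Cubic curves carry complete arcs with about $q/2$ points~\cite{vol87}, so only the constant can be improved. We do not optimize it (for primes Voloch's constant is better), and we do not treat even $q$.

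We start from Segre's lemma of tangents and his envelope~\cite{segre67}. The idea that the envelope of a large arc is non-classical with respect to conics comes from~\cite{SV,vol90,vol91,HK}. In Section~\ref{sec:conics} we obtain instead a family of conics over the whole dual plane, by a direct computation. In Sections~\ref{sec:descent} and~\ref{sec:reg} we show that $q=\e^m$ and that the family is given by one multiquadratic form in $m$ vectors. In Section~\ref{sec:var} we identify the arc with the $\F_\e$-points of an $m$-dimensional variety. Its tangent directions form a scattered linear set in the sense of~\cite{BlL}, and in Section~\ref{sec:tan} we deduce that $m=2$. Section~\ref{sec:chi} contains the applications.

\section{Arcs and Frobenius Powers}

In this section we state the main result and collect two algebraic tools. A standard reference for arcs is~\cite{BLs}.

\begin{definition}
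An \textbf{arc} is a subset of $\PG(2,q)$ with no three collinear points. It is \textbf{complete} if it lies in no larger arc. Identify $\PG(2,q)$ with $\F_{q^3}^*/\F_q^*$. For square $q$, a \textbf{Kestenband arc} is a projective image of the subgroup of order $q-\sqrt q+1$.
\end{definition}

Kestenband arcs are indeed arcs~\cite{kest,FHT,BS}. For odd $q$, every arc has at most $q+1$ points~\cite{BLs}.

\begin{theorem}\label{main}
Let $q$ be odd. An arc of $\PG(2,q)$ with at least $q+2-q/500$ points is contained in a conic, or $q$ is a square and the arc is contained in a Kestenband arc.
\end{theorem}

\begin{notation}
Throughout, $q$ is a power of the odd prime $p$ and $\F=\overline{\F}_q$. We let $x=(X_0,X_1,X_2)$ and $\K=\F(x)$. For a power $Q$ of $p$, the superscript $(Q)$ raises every entry of a vector, matrix or tensor to the power $Q$. We put $x'=x^{(q)}$.

The \textbf{content} of a tensor of forms is the gcd of its entries, and the tensor is \textbf{primitive} if the content is $1$. If the ratios of the entries of a primitive tensor are $Q$-th powers, then so are the entries. A \textbf{prime} is an irreducible form $\Delta$. Its valuation is $v_\Delta$ (the minimum over the entries, for tensors) and its function field is $\F(\Delta)$.

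For a symmetric matrix $M$ we write $M(u,v)=u^{\mathsf T}Mv$ and $M[u]=M(u,u)$. We denote by $M^\times$ the matrix of $(u,v)\mapsto M(x\times u,x\times v)$. The symbol $\doteq$ means equality up to a factor in $\F^*$.
\end{notation}

The first tool follows by comparing monomials.

\begin{lemma}\label{sep}
If $g\in\F[x][u]$ has coefficients of degree less than $Q$ and $g(x^{(Q)})=0$, then $g=0$.
\end{lemma}

\begin{lemma}\label{elim}
Let $g_1,g_2$ be forms of degree at most $e$ in $u=(u_0,u_1,u_2)$. Suppose that the coefficients of each are forms in $x$ of a common degree at most $d$. The following hold.
\begin{enumerate}
\item If $Q>2ed$ and $g_1,g_2$ are coprime over $\F(\Delta)$, then $\Delta$ does not divide both $g_i(x^{(Q)})$.
\item If $Q>2ed$ and $g_1,g_2$ are coprime over $\K$, then a common divisor of the $g_i(x^{(Q)})$ has degree at most $2ed$.
\item If $e=2$, $Q>4$ and $g_1,g_2$ are coprime over $\K$, then a squarefree common divisor of the $g_i^{(Q)}(x)$ has degree at most $4d$.
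\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be a common divisor, with $H=\Delta$ in (1). After a general linear change of $x$, and the matching change of $u$, the function $z=X_1/X_0$ is separating and of degree $\deg\Delta$ on each component $\Delta$ of $H$. Write the resultant with respect to $u_2$ as $c\cdot r(u_0,u_1)$ with $r$ primitive. Its coefficients have degree at most $2ed$, and $\Delta\nmid c$ in (1).

In (1) and (2), $H$ divides $c\cdot r(X_0^Q,X_1^Q)$. Suppose that a component $\Delta$ divides the second factor. Then $z^Q$ is a root of a non-zero polynomial over $\F(\Delta)$ of height at most $2ed\deg\Delta$. By Gauss's lemma a root has no larger height, so $Q\le 2ed$, a contradiction. Thus $H\mid c$, which proves (1) and (2).

In (3), a component not dividing $c$ would make $z$ algebraic of degree at most $4$ over $\F(\Delta)^Q$. This degree is $Q$, so again $H\mid c$.
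\end{proof}

\section{The Conics of a Large Arc}\label{sec:conics}

In this section we associate to a large arc a family of conics whose coefficients are $p$-th powers.

\begin{notation}
Until the end of Section~\ref{sec:tan}, $\A$ is a \textit{complete} arc, not a conic, of size $N=q+2-t$ with $1\le t\le q/500$. We work in the dual plane. For a point $a$ let $\ell_a=a\cdot x$, and let $L_a$ be the line $\ell_a=0$. Put $P=\prod_{a\in\A}\ell_a$. An $\F_q$-rational point is a \textbf{node}, a \textbf{tangent point} or an \textbf{external point} if it lies on two, one or none of the lines $L_a$, $a\in\A$. Finally, $\theta=\sum_i X_i^q\partial_i$.
\end{notation}

The curve $P=0$ has only ordinary double points. Hence forms of a fixed degree on the lines $L_a$ that agree at the nodes come from a form on the plane. The form $F$ below is Segre's envelope.

\begin{lemma}\label{FR}
There are forms $F$ and $R\neq0$, of degrees $2t$ and $3t-3$, such that $\theta(P^2F)=RP^3$. On each $L_a$ we have $F=f_a^2$, where $f_a$ has simple zeros exactly at the tangent points. At external points we have $RP=4F$.
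\end{lemma}
\begin{proof}
On $L_a$ we have $x\times x'=E_a\,a$, where $E_a$ vanishes simply at each rational point. Put $P_a=P/\ell_a$ and $f_a=E_a/P_a$, so that $x\times x'=f_a\nabla P$ on $L_a$. To first order at the node of $L_a$ and $L_b$, the vector $x\times x'$ is a multiple of $\ell_ba-\ell_ab$, while $\nabla P$ is a multiple of $\ell_ba+\ell_ab$. Hence $f_a=-f_b$ there, and the $f_a^2$ glue to a form $F$.

We have $\theta\ell_a=\ell_a^q$. Moreover $\theta(P_a^2F)=\theta(E_a^2)=0$ on $L_a$. Thus $\ell_a^3$ divides $\theta(P^2F)$, which defines $R$. At rational points $\theta$ acts as multiplication by the degree, so $RP^3=4P^2F$ there. There are $\binom q2+\binom t2>2t(q+1)$ external points. Therefore $F$ does not vanish at all of them, and $R\ne0$.
\end{proof}

\begin{lemma}\label{Psi}
There are a symmetric matrix $\Psi$ of forms of degree $4t-2$ and a vector $\Lambda$ of forms of degree $5t-4$ such that
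$$\Psi x=0,\qquad \adj\Psi=-R^2F\,xx^{\mathsf T},\qquad RF\,\nabla P=\Psi x'+P\Lambda .$$
Moreover, $\Psi(x)[u]=0$ for $a\in\A$ and $x,u\in L_a$.
\end{lemma}
\begin{proof}
Fix $a$. After a change of coordinates in $\mathrm{SL}_3(\F_q)$, we have $\ell_a=X_2$ and $(0:1:0)$ is a tangent point. Put $x=(1,z,y)$, $f=f_a$ and $E=z^q-z$. Let $G=P\sqrt F$ with $\sqrt F=f+O(y)$, and write
$$G=y(E+K_1y+K_2y^2+\cdots),\qquad K_i\in\F(z).$$
By Lemma~\ref{FR} we have $\theta G=\rho G^2$, where $\rho=R/(2\sqrt F^{\,3})$.

Consider a node $(z_b,0)$. Put $\zeta=z-z_b$, and let $\zeta+\mu_by=0$ be the equation of $L_b$. Expand $G=G_2+G_3+\cdots$ by degree in $(\zeta,y)$, so that $G_2=-y(\zeta+\mu_by)$. Up to terms that raise the degree by $q-1$, the operator $\theta$ acts on $G$ as $2-\zeta\partial_\zeta-y\partial_y$. Hence $G_3=0$ and $-2G_4=\rho(z_b,0)G_2^2$. This gives
$$K_2=-\rho(z_b,0)\,\mu_b\,\zeta+O(\zeta^2).$$
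Now $f^3K_2$ is the dehomogenization of a form of degree $q-1+3t$ on $L_a$, and it vanishes at the nodes. Thus $f^3K_2=P_aB$ with $\deg B=4t-2$. At the node, $2B=2f^4K_2/E=Rf\mu_b$.

On $L_a$ define $\phi=(-RfX_1,\,RfX_0,\,2B)$ and $\Psi=a\phi^{\mathsf T}+\phi a^{\mathsf T}$. At a rational vector representing a node, this matrix equals $-RF\Hess P$. That value does not depend on the choice of the line, so the matrices glue. On $L_a$ we have
$$\Psi x=0,\qquad \adj\Psi=-R^2f^2xx^{\mathsf T},\qquad \Psi x'=RfE\,a=RF\,\nabla P.$$
The first two identities have degree less than $N$, so they hold on the plane. The third defines $\Lambda$.
\end{proof}

\begin{proposition}\label{Gamma}
There is a primitive non-singular symmetric matrix $\Gamma$ of forms of degree $D$, with $0<D\le10t-8$, whose entries are $p$-th powers and for which the following hold. Put $F_0=\Gamma[x]$ and $W=\Psi/R$.
\begin{enumerate}
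\item $F_0\,\Gamma[x']$ is a square.
\item $W=\sigma\,(\adj\Gamma)^\times$, where $\sigma\in\K$ satisfies $\sigma^2=-F/(F_0\det\Gamma)$. Moreover, $R^2F_0^3=-4F^3\det\Gamma$.
\item $(\adj\Gamma)[a]$ vanishes on $L_a$ for all $a\in\A$.
\item We have
\begin{equation}\label{Wx}
Wx'=F\,\nabla P+\tfrac12P\,\nabla F-PF\,\nabla F_0/F_0 .
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Define
$$\lambda=\frac{\Lambda}{RF}+\frac{\nabla F}{2F},\qquad M=\lambda\lambda^{\mathsf T}+\frac{2\Psi}{F^2},\qquad C=\frac{RP}{F}-\lambda\cdot x'.$$
Euler's formula gives $\lambda\cdot x=N+t=2$ in $\F$. Hence $Mx=2\lambda$ and $M[x]=4$. Since $\Psi$ has rank $2$, the matrix $M$ is non-singular. Substituting $RF\,\theta P=\Psi[x']+P\,\Lambda\cdot x'$ into $2F\theta P+P\theta F=RP^2$ gives $C^2=M[x']$.

Let $\partial$ be a partial derivative. It kills $x'$, so Lemma~\ref{Psi} gives $\partial C=\nu C+A\cdot x'$, where $RF\nu$ and $(RF)^2A$ are polynomial. Differentiate $C^2=M[x']$ and square the result. We obtain
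$$4M[x']\,(A\cdot x')^2=\big((\partial M-2\nu M)[x']\big)^2 .$$
After multiplication by $(RF)^6$, the coefficients have degree less than $30t<q$. By Lemma~\ref{sep} the identity holds with an indeterminate $u$ in place of $x'$. Since $M[u]$ is irreducible, it follows that $A=0$ and $\partial M=2\nu M$.

Thus the ratios of the entries of $M$ are $p$-th powers. We may write $M=4\Gamma/F_0$ with $\Gamma$ primitive, of degree at most $10t-8$, and with $p$-th powers as entries. Part (1) follows from $C^2=M[x']$. We have $\lambda=2\Gamma x/F_0=\nabla F_0/F_0$, which gives (4).

Next, $(\adj\Gamma)^\times=F_0\Gamma-(\Gamma x)(\Gamma x)^{\mathsf T}$, so
$$\Psi=2F^2F_0^{-2}(\adj\Gamma)^\times.$$
The adjugate of $(\adj\Gamma)^\times$ is $F_0\det\Gamma\cdot xx^{\mathsf T}$. Hence (2) and (3) follow from Lemma~\ref{Psi}. If $D=0$, then (3) places $\A$ on a non-singular conic, contrary to our assumptions.
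\end{proof}

\section{Frobenius Descent}\label{sec:descent}

In this section we show that $\Gamma$ comes from a constant tensor, by repeatedly extracting roots.

\begin{notation}
Write $\Gamma=T_1^{(\e)}$, where $\e$ is the largest possible power of $p$. Put $\delta=D/\e$ and $\Phi=T_1[x^{(q/\e)}]$, so that $\Gamma[x']=\Phi^\e$. By a tensor $T[u_1,\dots,u_j]$ we mean a polynomial that is a quadratic form in each vector $u_i$.
\end{notation}

We will use the following observation. If $T$ is primitive, then every prime has multiplicity at most $2$ in the content of $T^{(\e)}[x,u_2,\dots,u_j]$. Indeed, the second derivatives in $x$ recover $2T^{(\e)}$. In particular, $v_\Delta(F_0)\le2$.

\begin{definition}
A \textbf{level} is a triple $(T,Q,\xi)$. Here $T$ is a primitive tensor of forms of degree $d$, $Q$ is a power of $p$, and $\xi\in\K$ has numerator $\xi^+$ and denominator $\xi^-$ of degree at most $8d$. We require $33d<Q$ and
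\begin{equation}\label{level}
T^{(\e)}[x,u_1,\dots,u_{j-1}]=\xi\;T[u_1,\dots,u_{j-1},x^{(Q)}].
\end{equation}
\end{definition}

Comparing degrees in \eqref{level} gives $\e d+2=\deg\xi+d+2Q$. Therefore
\begin{equation}\label{deg}
(\e-9)d\le 2Q-2 .
\end{equation}

\begin{lemma}\label{first}
The triple $(T_1,\,q/\e,\,F_0/\Phi)$ is a level, and $\e\ge93$.
\end{lemma}
\begin{proof}
Put $Q=q/\e$. Then $Q\ge50\delta$. By Proposition~\ref{Gamma}(1), $F_0=F_1H_1^2$ and $\Phi=F_1H_2^2$ with $F_1$ squarefree. The form $H_1$ is squarefree and divides $\nabla F_0=2\Gamma x$. Hence it divides $\det T_1$, and $\deg H_1\le3\delta$.

By the maximality of $\e$, some partial derivative $\partial T_1$ is not proportional to $T_1$. The form $H_2$ divides $T_1[x^{(Q)}]$ and $(\partial T_1)[x^{(Q)}]$. Lemma~\ref{elim}(2) gives $\deg H_2\le4\delta$, so we have a level. Finally, $2Q+\delta=\deg\Phi\le D+2+8\delta$. Hence $\e\ge(2q-7D)/(D+2)\ge93$.
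\end{proof}

\begin{lemma}\label{step}
There are an integer $m\ge2$ with $q=\e^m$ and levels $(T_j,\e^{m-j},\xi_j)$ for $1\le j\le m$, starting with that of Lemma~\ref{first}, where $T_j$ has $j$ arguments. They satisfy
\begin{equation}\label{rec}
\begin{aligned}
\xi_jT_j[u_1,\dots,u_j]&=\zeta_j^\e\,T_{j+1}^{(\e)}[x,u_1,\dots,u_j],\\
T_j[u_1,\dots,u_j]&=\zeta_j\,T_{j+1}[u_1,\dots,u_j,x^{(\e^{m-j-1})}]
\end{aligned}
\end{equation}
for some $\zeta_j\in\K$. Moreover, $T_m$ and $\xi_m$ are constant.
\end{lemma}
\begin{proof}
Let $(T,Q,\xi)$ be the last level constructed. Suppose that $Q\ge\e$, and put $X=\xi T$. Substitute $x+v$ for $x$ in \eqref{level}, working modulo $(v_0^\e,v_1^\e,v_2^\e)$. This fixes $\e$-th powers, so the left side has degree at most $2$ in $v$. Let $X_{\le2}$ be the part of $X(x+v)$ of degree at most $2$ in $v$. Then
$$\big(X(x+v)-X_{\le2}\big)[u_1,\dots,u_{j-1},x^{(Q)}]=0 .$$
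Multiply by $\xi^-(x+v)\,\xi^-(x)^3$. The coefficients become polynomials in $x$ of degree at most $33d<Q$, so Lemma~\ref{sep} gives $X(x+v)=X_{\le2}$.

Expand $X$ over $\K^\e$ in the monomials $x^I$ with all exponents below $\e$. We have just shown that only terms with $|I|\le2$ occur. Since $X$ is homogeneous of degree $\equiv2\pmod\e$, only $|I|=2$ occurs. Thus $X=\zeta^\e\,T'^{(\e)}[x,u_1,\dots,u_j]$ with $T'$ primitive, say of degree $d'$. Substitute this into \eqref{level} and compare the coefficients of the $x^I$. This gives $T=\zeta\,T'[u_1,\dots,u_j,x^{(Q/\e)}]$. Hence $T'$ satisfies \eqref{level} with $Q'=Q/\e$ and $\xi'=\xi\zeta^{1-\e}$.

It remains to bound degrees. Let $\mathscr F(T)$ and $\mathscr L(T)$ be the $\K$-spans of the quadratic forms obtained by fixing all arguments but the first, respectively the last. By \eqref{rec}, $\mathscr F(T)\subseteq\mathscr F(T')$ and $\mathscr L(T)\subseteq\K\cdot\mathscr L(T')^{(\e)}$. So both spans of $T'$ contain a non-singular form. For $T_2$ they have the same dimension. It is at least $2$, as otherwise $T_1$ would be proportional to an $\e$-th power. By induction, each span of $T'$ contains two coprime forms that are $\F$-linear combinations of the defining ones.

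The numerator of $\xi'$ divides the content of $T'^{(\e)}[x,\cdot\,]$. This content has degree at most $8d'$ by Lemma~\ref{elim}(3). Thus \eqref{deg} holds for $T'$, and $33d'<Q'$. The denominator of $\xi'$ divides the content of $T'[\,\cdot\,,x^{(Q')}]$, which has degree at most $4d'$ by Lemma~\ref{elim}(2). So $(T',Q',\xi')$ is a level.

The process stops when $Q<\e$. Then $Q\le\e/3$, and \eqref{deg} forces $d=0$. Hence $\xi$ is constant and $Q=1$. This does not happen at the first level, since $\delta>0$.
\end{proof}

\begin{notation}
Rescale $T_m$ so that $\xi_m=1$, and define
$$\bF(x_0,\dots,x_{m-1})=T_m^{(\e)}[x_0,x_{m-1},\dots,x_1].$$
Indices are taken modulo $m$. Let
$$\varphi(x_0,\dots,x_{m-1})=(x_{m-1}^{(\e)},x_0^{(\e)},\dots,x_{m-2}^{(\e)}).$$
By \eqref{level} for $T_m$ we have $\bF\circ\varphi=\bF^\e$. We regard $\varphi$ as a Frobenius map over $\F_\e$. Its fixed points are the $\bar x=(x,x^{(\e)},\dots,x^{(\e^{m-1})})$ with $x$ rational over $\F_q$.

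For a polynomial $G$ in $x_0,\dots,x_{m-1}$ put $\bar G=G(\bar x)$. If $G\ne0$ has degree less than $\e$ in each $x_j$, then $\bar G\neq0$. Let $\bG(x_1,\dots,x_{m-1})$ be the matrix of $\bF$ as a quadratic form in $x_0$.
\end{notation}

By \eqref{rec} we have $T_m[u,x^{(\e^{m-2})},\dots,x]=c\,T_1[u]$ for a form $c$. Taking $u=x^{(q/\e)}$ and using the symmetry of $T_m$, we obtain
\begin{equation}\label{content}
\bar\bG=c^\e\,\Gamma,\qquad \bar\bF=c^\e F_0=c\,\Phi,\qquad \Phi=c^{\e-1}F_0 .
\end{equation}

The form $\bF$ is irreducible. Indeed, it is a non-singular conic in each argument, so its irreducible factors partition $\Z/m\Z$, and the partition is invariant under shifts. The indices $0$ and $1$ lie in the same part, as otherwise $\Gamma$ would be constant or an $\e^2$-th power.

\section{Regularity}\label{sec:reg}

In this section we show that $F_0$ divides $F$ and that $c$ is constant. Write $\adj\Gamma=R^*\,\Gamma^*$ with $\Gamma^*$ primitive.

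\begin{proposition}\label{reg}
The following hold.
\begin{enumerate}
\item $\det\Gamma\doteq R^{*2}$ and $\adj\Gamma^*\doteq\Gamma$.
\item $F_0$ is squarefree. There is a form $w$ with $F=F_0w^2$ and $R\doteq w^3R^*$.
\item $\Gamma^*[a]$ vanishes on $L_a$ for all $a\in\A$.
\item $\Gamma^*[x\times x']$ lies in the ideal generated by $R^*$ and $\Gamma(x,x')$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a prime $\Delta$ and write $v=v_\Delta$. We first show that
\begin{equation}\label{nz}
\Gamma^{*\times}\not\equiv0\pmod\Delta .
\end{equation}
Otherwise $x\cdot u$ would divide $\Gamma^*[u]$ over $\F(\Delta)$. The coefficients of $\Gamma^*[u]$ are $p$-th powers and $p$ is odd. So the factor would be defined over $\F(\Delta)^p$, which is impossible.

Since $\adj\adj\Gamma=\det\Gamma\cdot\Gamma$, the number $g=v(\det\Gamma)-2v(R^*)$ is a non-negative multiple of $\e$. By Proposition~\ref{Gamma}(2) and \eqref{nz},
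$$2v(W)=v(F)-v(F_0)-g.$$
Suppose that $v(W)\le-3$, and put $W_0=\Psi/\Delta^{v(\Psi)}$. The right side of \eqref{Wx} has at most a simple pole, so $\Delta^2\mid W_0x'$. Choose a row $r$ of $W_0$ and an index $i$ with $r_i\not\equiv0$. Then $r\cdot x=0$ and $\partial_ir\cdot x=-r_i$, so $r$ and $\partial_ir$ are independent modulo $\Delta$. Both are orthogonal to $x'$ modulo $\Delta$. This contradicts Lemma~\ref{elim}(1).

Thus $v(W)\ge-2$. Also $v(F)\le2$ by Lemma~\ref{FR}. Hence $g\le6$, and so $g=0$. This proves (1). It also shows that $F=F_0w^2$ for some $w\in\K$, with $W\doteq w\,\Gamma^{*\times}$ and $R\doteq w^3R^*$.

Suppose that $\Delta^2\mid F_0$. Since $\Hess F_0=2\Gamma$, the matrix $\Gamma$ is a non-zero multiple of $\nabla\Delta\,\nabla\Delta^{\mathsf T}$ modulo $\Delta$. By (1), so is $\Gamma^{*\times}$. By \eqref{content}, $\Delta$ divides $\Gamma[x']$, and hence $\nabla\Delta\cdot x'$. As $v(w)\ge-1$, the vector $Wx'$ has no pole along $\Delta$. Then \eqref{Wx} forces $\Delta\mid PF$. So either $\Delta=\ell_a$ with $a\in\A$, or $\Delta^2\mid F$.

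In both cases $\Delta$ meets each line $L_b$ other than itself transversally, and the points obtained for different $b\in\A$ are distinct. If $\ell_b\nmid R^*$, then $\Gamma^{*\times}[u]=0$ for $x,u\in L_b$ by Proposition~\ref{Gamma}(3). So $\Gamma^{*\times}$ vanishes at those points. There are at least $(N-15t-1)\deg\Delta$ of them, while $\deg\Gamma^{*\times}\le5t$. This contradicts \eqref{nz}. Hence $F_0$ is squarefree, $w$ is a form, and (2) follows.

Finally, \eqref{Wx} and Lemma~\ref{FR} give
$$W[x']=\tfrac12RP^2-2Pw^2\,\Gamma(x,x').$$
Dividing by $w$ proves (4). It also shows that $\Gamma^*[x\times x']$ vanishes on $L_a$, which is (3).
\end{proof}

\begin{notation}
Write $\adj\bG=\mathbf G\,\bG^*$ with $\bG^*$ primitive. Since $\bG$ is primitive, $\adj\bG^*=\bK\,\bG$ for a polynomial $\bK$. We have $\det\bG=\bK\mathbf G^2$ and $\det\bG^*=\bK^2\mathbf G$. The matrix $\bG^*$ has degree at most $4$ in each $x_j$, and $\bar\bG^*$ is a multiple of $\Gamma^*$.
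\end{notation}

\begin{proposition}\label{lin}
The matrix $\bG^*$ is linear in $x_{m-1}$, so $\bK$ does not involve $x_{m-1}$. Moreover, $c$ is constant.
\end{proposition}
\begin{proof}
Put $Q=\e^{m-1}$, and let $n$ be the degree of $\bG^*$ in $x_{m-1}$. Substitute $x_j=x^{(\e^j)}$ for $1\le j\le m-2$, and $x_{m-1}=u$. This gives a matrix $B(u)$ whose coefficients have degree at most $4.05\,\e^{m-2}$.

The first level gives $(\e+7)\delta\ge2Q-2$. Hence $\deg\Gamma^*=D/2>0.9\,Q$, and $n\ge1$. Two general combinations of the entries of $\bG^*$ are coprime. They remain coprime in $u$ after the substitution, because their resultant has degree at most $32<\e$ in each $x_j$. By Lemma~\ref{elim}(2), the content of $B(x^{(Q)})$ has degree at most $33\,\e^{m-2}$. Thus
$$nQ-33\,\e^{m-2}\le D/2\le\e+\dots+\e^{m-1}<1.02\,Q,$$
and $n=1$.

Suppose that a prime $\Delta$ divides $c$. By \eqref{content}, $\Gamma[x']\equiv0\pmod\Delta$ and $v_\Delta(\xi_1)<0$. The first line of \eqref{rec} gives $v_\Delta(\zeta_1)<0$. Let $B'$ be the primitive part of $B$. Then $\adj B'(u)$ is a polynomial multiple of the matrix of $T_2^{(\e)}[\,\cdot\,,u]$. At $u=x^{(Q)}$ the latter equals $\zeta_1^{-\e}\Gamma$, while $B'(x^{(Q)})$ is a polynomial multiple of $\Gamma^*$. By Proposition~\ref{reg}(1), $B'(x^{(Q)})\equiv0$.

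Take an entry of $B'$ that is non-zero modulo $\Delta$, and raise it to the power $\e$. This gives a linear form $g_1\not\equiv0$, with coefficients of degree at most $5Q$, such that $g_1(x')\equiv0$. If $\Gamma$ is non-singular modulo $\Delta$, then $g_1$ and $\Gamma[u]$ contradict Lemma~\ref{elim}(1).

Otherwise $\Delta\mid R^*$, and $\Gamma[u]\equiv h\,(\pi\cdot u)^2$ has rank one. Then $\pi\cdot x'\equiv0$, so $\Gamma^*[x\times x']\equiv0$ by Proposition~\ref{reg}(4). We have $\pi\cdot x\not\equiv0$ because $F_0$ is squarefree. By \eqref{nz}, $\Gamma^*[x\times u]$ defines two lines through $x$, so it is coprime to $\Gamma[u]$ modulo $\Delta$. This again contradicts Lemma~\ref{elim}(1).
\end{proof}

From now on we may assume that $\Gamma=\bar\bG$ and $F_0=\bar\bF$. In particular, $t_0:=(q-1)/(\e-1)\le t$. Moreover, $\bar\bK$ divides $\det\Gamma$, so $R$ vanishes wherever $\bar\bK$ does.

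\section{The Variety of a Large Arc}\label{sec:var}

In this section we realize $\A$ as the set of $\F_\e$-points of an $m$-dimensional variety.

\begin{notation}
For $a\in\A$ put $a_j=a^{(\e^j)}$ and $\Pi_a=\prod_jL_{a_j}$. Let $\bG_j^*$ and $\bK_j$ be the conjugates of $\bG_0^*=\bG^*$ and $\bK_0=\bK$ under $\varphi$. They do not involve $x_j$. A \textbf{$j$-root} is a point $b$ with $x_j\cdot b=0$ and $\bG_j^*[b]=0$. The discriminant of this system is $\bK_j\bF$, up to squares. We write $\bG_j^*[b]=x_{j-1}\cdot\psi_j(b)$.
\end{notation}

Let $G$ be multihomogeneous, of degree at most $e<\e$ in each $x_j$. Then $G$ vanishes on $\Pi_a$ if and only if $\bar G$ vanishes on $L_a$. This has two consequences. First, by Proposition~\ref{reg}(3), $a_j$ is a $j$-root at all points of $\Pi_a$. Second,
\begin{equation}\label{dense}
\text{a non-zero $G$ vanishes on $\Pi_a$ for at most $et$ points $a\in\A$.}
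\end{equation}

\begin{theorem}\label{Z}
There is a $\varphi$-stable irreducible variety $Z\subseteq(\P^2)^m$ of dimension $m$ with the following properties.
\begin{enumerate}
\item If $b\in Z$ and $x_j\in L_{b_j}$ for all $j$, then $b_j$ is a $j$-root for all $j$.
\item If $b\in\PG(2,q)$ and $\bar b\in Z$, then $b\in\A$.
\item There is $a\in\A$ such that $\bar a$ is a smooth point of $Z$ and $\det\bG^*$ does not vanish identically on $\Pi_a$. Moreover, sending $x\in\Pi_a$ to the $j$-roots other than the $a_j$ is a birational map $\Pi_a\dashrightarrow Z$.
\end{enumerate}
\end{theorem}
\begin{proof}
By the quadratic formula, a $j$-root $b_j$ has coordinates of degree at most $4$ in each $x_l$, counting $\sqrt{\bK_j\bF}$ with half the degree of $\bK_j\bF$. On $\Pi_a$ the vector $\psi_0(a_0)$ is a multiple of $a_{m-1}$. Hence the norm of $\bG_{m-1}^*[\psi_0(b_0)]$ vanishes on every $\Pi_a$. It has degree at most $56$ in each variable, so it is zero by \eqref{dense}. Also $\psi_0(b_0)\neq0$, since $\bG^*$ is primitive and non-singular.

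Thus $\psi_j$ maps $j$-roots to $(j-1)$-roots. It follows that all the $\bK_j$ agree modulo squares. As $\bK_j$ does not involve $x_j$, each is a square, say $\bK_j=\bJ_j^2$. So all roots are rational maps on the irreducible variety $Y:y^2=\bF$. Fix $b_0$, and put $b_{j-1}=\psi_j(b_j)$ for $j=m,\dots,2$.

Call $a$ \textit{good} if neither $\det\bG^*$ nor $\psi_0(a_0)$ vanishes identically on $\Pi_a$. Applying \eqref{dense} to $\det\bG^*$ and to the norm of a coordinate of $\psi_0(b_0)$, we see that at most $36t$ points are not good. For good $a$, the conjugate conditions hold as well. Hence $Y$ has a sheet over $\Pi_a$ on which $b_j=a_j$ for all $j$.

For $l\neq j$, replace $x_l$ by $b_l\times e$ in $\bG_j^*[b_j]$, where $e$ is an arbitrary vector. The result vanishes on the sheets just described. Its norm has degree at most $56$ in each variable, and $N>92t$. So it is zero by \eqref{dense}.

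Let $\mathscr Y$ be the closure of the set of pairs $(x,b)$ coming from $Y$. At a general point of $\mathscr Y$ all roots are simple. We have shown that they remain roots when $x_l$ moves along $L_{b_l}$. Hence $\mathscr Y$ is closed under these motions, and
$$\mathscr Y=\{(x,b): b\in Z,\ x_j\in L_{b_j}\text{ for all }j\}$$
for an irreducible variety $Z$ of dimension $2m-m=m$. This gives (1). For good $a$ and general $x\in\Pi_a$, both $\mathscr Y$ and $\varphi(\mathscr Y)$ contain $(x,\bar a)$, where the roots are simple. So they coincide, and $Z$ is $\varphi$-stable.

For good $a$, the other sheet over $\Pi_a$ gives a map to $Z$ with inverse $b\mapsto(a_j\times b_j)_j$. This map is therefore birational. Choose a second good point $a'$ such that $\bar\bK\neq0$ at the node $x$ of $L_a$ and $L_{a'}$. The map $\Pi_{a'}\dashrightarrow Z$ is regular at $\bar x$, with value $\bar a$, and its inverse is regular at $\bar a$. This proves (3).

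For (2), suppose that $b\notin\A$. By completeness $L_b$ contains a node, so $\ell_b\nmid F$. Hence $L_b$ has at most $2t$ tangent points, and between $N/2-t$ and $N/2$ nodes. At each of these nodes there are three $0$-roots. Thus the discriminant vanishes, which forces $\bar\bK=0$ and $R=0$ there. Therefore $\ell_b\mid R$. But $L_b$ has more than $2t$ external points. At one of them $F\neq0$, and then $R\ne0$ by Lemma~\ref{FR}. This is a contradiction.
\end{proof}

\section{Tangent Directions}\label{sec:tan}

In this section we study $Z$ to second order at one point, and we prove Theorem~\ref{main}.

\begin{notation}
Fix $a$ as in Theorem~\ref{Z}(3). Let $u_j\in\F^2$ be conjugate affine coordinates centred at $a_j$. We identify $L_{a_j}$ with the projective line of directions $z_j$. Let $T$ be the tangent space of $Z$ at $\bar a$. It is defined over $\F_\e$, and \textit{rational} now means fixed by $\varphi$.

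Let $\lambda_j:T\to\F^2$ be the differential of $u_j$, with kernel $\Lambda_j$. Let $I_j$ be the ideal of $\Lambda_j$. Put $\rho_j=\det(z_j,\lambda_j)\in T^*$. We abbreviate $G(\lambda_0(v),\dots,\lambda_{m-1}(v))$ to $G(\lambda)$. For $A\subseteq\Z/m\Z$, let $r(A)$ be the codimension of $\bigcap_{j\in A}\Lambda_j$.
\end{notation}

On $\Pi_a$ the conic $\bG^*$ passes through $a_0$. The square of its linear part in $u_0$ is its discriminant. Hence $\bF\doteq f^2$ on $\Pi_a$, where $f$ is multilinear and can be scaled to be defined over $\F_\e$. By Theorem~\ref{Z}(1), after cancelling common factors, we have
\begin{equation}\label{local}
J(u_1,\dots,u_{m-2})\,f(u_0,\dots,u_{m-1})+g(u_0,\dots,u_{m-1})=0\qquad\text{on }Z.
\end{equation}
Here $J$ and $g$ are coprime and multihomogeneous, and $g$ is quadratic in $u_0$. The factor $J$ omits $u_{m-1}$ by Proposition~\ref{lin}. Moreover $f\nmid g$, since the conic is non-singular.

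\begin{lemma}\label{scat}
The form $f$ is irreducible and $f\doteq\det(\rho_0,\dots,\rho_{m-1})$. At a rational point $z$, the forms $\rho_j$ have corank at most $1$. Moreover, $r(A)\ge|A|+1$ for every proper non-empty $A$.
\end{lemma}
\begin{proof}
Since $F_0\mid F$, the binary form $\bar f$ has $t_0$ simple zeros, all defined over $\F_q$. A non-constant factor of $f$ omitting $u_0$ would make $\bar f$ divisible by an $\e$-th power. So $f$ is irreducible.

For rational $z$, the common kernel of the $\rho_j$ is $\varphi$-stable. Its rational vectors are the $v$ with $\lambda_0(v)$ in the direction $z_0$. There are $t_0<q+1$ rational points in $\P(T)$, so the determinant is not identically zero.

By \eqref{local}, the map $\Pi_a\dashrightarrow Z$ is given by $u_0=-(Jf/g)(z)\,z_0$ and its conjugates. A curve crossing $f=0$ at a general point $z$ thus maps to a curve through $\bar a$, whose tangent vector is non-zero and is killed by all the $\rho_j$. So $f$ divides the determinant, and both are multilinear.

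The $t_0$ zeros of $\bar f$ therefore come from distinct rational points of $\P(T)$. This bounds the corank. Finally, $r(A)\le|A|$ would make the determinant zero or reducible.
\end{proof}

\begin{remark}
Lemma~\ref{scat} says that the tangent lines to $\A$ at $a$ defined by $F_0$ form a scattered $\F_\e$-linear set of rank $m$ in $\PG(1,\e^m)$. Equivalently~\cite{sheekey}, they give a two-dimensional MRD code in $\F_{\e^m}^m$.
\end{remark}

Let $V(z_1,\dots,z_{m-1})\in T$ be the vector of cofactors of $\rho_1,\dots,\rho_{m-1}$. Then $f\doteq\rho_0(V)$, so $V$ is primitive. We have
\begin{equation}\label{cof}
V(\lambda)=\gamma_0(v)\,v,\qquad \lambda_l(V)=D_l\,z_l,\qquad D_l(\lambda)=\gamma_0\qquad(l\ne0).
\end{equation}
Here $\gamma_0$ is a form of degree $m-2$ on $T$, and $D_l$ is multilinear in the $z_h$ with $h\neq0,l$. Let $\gamma_j$ be the conjugates of $\gamma_0$.

For rational $v\ne0$, the forms $\rho_j$ at $z=\lambda(v)$ satisfy a unique relation. It is $\varphi$-stable, so all its coefficients are non-zero. Thus $\gamma_j(v)\neq0$.

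Since $f(\lambda)=0$, the function $f(u)$ vanishes to order at least $m+1$ on $Z$ at $\bar a$. Its term of degree $m+1$ is a form $\kappa$ on $T$, defined over $\F_\e$. By \eqref{local},
\begin{equation}\label{kappa}
J(\lambda)\,\kappa=-g(\lambda).
\end{equation}

Suppose that $\gamma_0(v)\neq0$ and $\lambda_j(v)\neq0$ for all $j$. The conditions $u_l\parallel\lambda_l(v)$, for $l\ne0$, then cut out a curve in $Z$ that is smooth at $\bar a$, with tangent $v$. Let $C_v$ be its component through $\bar a$. Restricting $f$ to $C_v$ shows that \textit{$\kappa(v)=0$ if and only if $b_0(C_v)$ meets its tangent line at $a_0$ with multiplicity at least $3$.}

\begin{lemma}\label{aniso}
We have $\kappa(v)\ne0$ for every rational $v\neq0$.
\end{lemma}
\begin{proof}
For general $v$, the curve $C_v$ is the image of $z_0\mapsto(z_0,\dots,z_{m-1})$ in Theorem~\ref{Z}(3). So it is a rational curve, and $b_0$ maps it birationally onto a conic. The curves $C_v$ form a family that is smooth at $\bar a$. By specialization, every $C_v$ is a rational curve on which $b_0$ has total degree at most $2$.

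Let $v$ be rational with $\kappa(v)=0$. Then $b_0(C_v)$ is a line. Hence $C_v$ is the unique component through $\bar a$ of the set given by $u_j\parallel\lambda_j(v)$ for \textit{all} $j$. So $C_v$ is $\varphi$-stable, and its normalization has $\e+1$ rational points. Their images under $b_0$ are at least $(\e+1)/2$ collinear points. They belong to $\A$ by Theorem~\ref{Z}(2), which is impossible.
\end{proof}

We now use Chevalley's theorem: a form over $\F_\e$ in $m$ variables, of positive degree less than $m$, has a non-trivial zero.

\begin{lemma}\label{sing}
The form $\kappa$ is irreducible over $\F_\e$ and coprime to each $\gamma_j$. If $\gamma_0\notin I_0$, then $\kappa\in I_j^2$ for all $j$.
\end{lemma}
\begin{proof}
By Lemma~\ref{aniso}, every factor of $\kappa$ over $\F_\e$ has degree at least $m$. So $\kappa$ is irreducible. The number of its geometric components divides $m+1$, and is therefore coprime to $m$. Hence $\varphi^m$ permutes the components transitively, and some power of $\varphi$ fixes each of them while shifting the indices by $1$. Now $\gamma_j$ is $\varphi^m$-stable and has smaller degree than $\kappa$, so they are coprime.

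We claim that every irreducible factor of $J(\lambda)$ divides $\gamma_0$. Let $\mathscr C$ be a component of $J(\lambda)=0$ for which this fails. Let $v\in\mathscr C$ be general and $z=\lambda(v)$. By \eqref{cof}, $(z_1,\dots,z_{m-1})$ is a general point of a component of $J=0$. Hence $g(\,\cdot\,,z_1,\dots,z_{m-1})\neq0$. By \eqref{local} this binary form vanishes on $C_v$, so $b_0(C_v)$ is a line and $\kappa(v)=0$. Thus $\mathscr C$ is a component of $\kappa=0$, and $\gamma_j(v)\neq0$ for all $j$.

Let $E_j$ be the common kernel of the $\rho_l$ with $l\neq j-1,j$. Since $J$ omits $u_0$ and $u_{m-1}$, we have $E_0\subseteq\mathscr C$. Shifting the indices gives $E_j\subseteq\mathscr C$ for all $j$. The $\rho_l$ satisfy a unique relation $\sum_ld_l\rho_l=0$, with all $d_l\ne0$. A linear form vanishing on every $E_j$ can be written as $\sum_l\alpha_l\rho_l$, with $\alpha_{j-1}/d_{j-1}=\alpha_j/d_j$ for all $j$. So it is zero, and the $E_j$ span $T$. This is impossible at a smooth point of $\mathscr C$, and the claim follows.

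If $\gamma_0\notin I_0$, then $J(\lambda)\notin I_0$. We have $g(\lambda)\in I_0^2$, and $I_0^2$ is primary. So \eqref{kappa} gives $\kappa\in I_0^2$. The other indices follow by conjugation.
\end{proof}

\begin{definition}
A proper non-empty set $A\subseteq\Z/m\Z$ is \textbf{tight} if $r(A)=|A|+1$.
\end{definition}

\begin{lemma}\label{tight}
If $m\ge4$, then there is a tight set $A$ with $2\le|A|\le m-2$.
\end{lemma}
\begin{proof}
Suppose not. Consider a component of $D_l=0$. Let $A\not\ni0$ be the set of $h\neq0$ with $\lambda_h(V)=0$ on it. At a general point $V\ne0$, and $V$ determines the $z_h$ with $h\notin A\cup\{0\}$. Therefore $m-2\le(m-1-r(A))+|A|$, and $A$ is tight. Since $V\neq0$, we have $r(A)<m$. Hence $A=\{l\}$, and the component is the closure of the image of $\Lambda_l$. So the $D_l$ are irreducible. They are pairwise distinct, as they involve different variables.

Suppose that $\gamma_0\in I_0$. By \eqref{cof}, $D_{m-1}(z_1,\dots,z_{m-2})$ vanishes on the image of $\Lambda_0$. Apply the previous paragraph with the index $m-1$ in place of $0$. It shows that this image is dense in the zero set of an irreducible multilinear form $D'(z_1,\dots,z_{m-2})$ with $D'(\lambda)\doteq\gamma_{m-1}$. Hence $\gamma_0\doteq\gamma_{m-1}$, and a multiple of $\gamma_0$ is defined over $\F_\e$. By Chevalley's theorem it has a non-trivial rational zero, a contradiction.

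Thus $\kappa\in I_l^2$ for all $l$, by Lemma~\ref{sing}. Then $\prod_{l\neq0}D_l^2$ divides $\kappa(V)$. Substituting $z=\lambda(v)$, we find that $\gamma_0^{2(m-1)}$ divides $\gamma_0^{m+1}\kappa$. Hence $\gamma_0\mid\kappa$, contrary to Lemma~\ref{sing}.
\end{proof}

The next lemma uses the standard uncrossing argument for submodular functions.

\begin{lemma}\label{pair}
If $m\ge3$, then there is a tight pair $\{0,s\}$ with $\gcd(s,m)=1$.
\end{lemma}
\begin{proof}
For $m=3$ every pair is tight, so assume $m\geq4$. Let $\mathscr T$ be either the family of tight sets or the family of their complements. Then $\mathscr T$ is invariant under shifts. By submodularity and Lemma~\ref{scat}, if two members meet and their union is proper, then their union and intersection are members.

We claim that no member $B$ with $|B|\ge2$ lies in a coset of a proper subgroup $H$. We may assume that $B\subseteq H$. Let $i>1$ be the index of $H$.

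If $B$ is tight, then $r(B)<2|B|$. So there is a non-trivial relation $\sum_{j\in H}\det(z_j,\lambda_j)=0$ with $z_j\in\F^2$. The space of such relations is $\varphi^i$-stable, so we may take one fixed by $\varphi^i$. Its $i$ conjugates are independent relations among the $\rho_j$ at a rational point.

If the complement of $B$ is tight, then there is a vector $v\neq0$ killed by all $\lambda_j$ with $j\notin H$. Again we may take it fixed by $\varphi^i$. Its $i$ conjugates are independent, and they lie in the kernel of the $\rho_j$ at a rational point. Both cases contradict Lemma~\ref{scat}, which proves the claim.

By Lemma~\ref{tight}, one of the two families has a member $B$ with $2\le|B|\le m/2$. Choose $B$ of least size. By minimality, distinct translates of $B$ share at most one element. If $B$ had a non-trivial stabilizer, it would then be a single coset, contrary to the claim. So the differences of $B$ are distinct, and $m\ge|B|^2-|B|+1$.

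Suppose that $B$ contains three elements $0,\alpha,\beta$. Then $(B+\alpha)\cup(B+\beta)$ is a member that meets $B$ in $\{\alpha,\beta\}$. Its union with $B$ has $3|B|-3<m$ elements. So $\{\alpha,\beta\}$ is a member, contradicting minimality.

Hence a pair $\{0,s\}$ is a member, and $\gcd(s,m)=1$ by the claim. Taking unions shows that $\{0,s,\dots,(m-3)s\}$ is a member too. Thus in either case a translate of $\{0,s\}$ is tight.
\end{proof}

\begin{proposition}\label{two}
We have $m=2$.
\end{proposition}
\begin{proof}
Suppose that $m\ge3$, and take $s$ as in Lemma~\ref{pair}. The ideals $I_0$ and $I_s$ share a linear form $v_s$, unique up to scalars. We may choose it defined over $\F_q$. Its conjugates satisfy $v_j,v_{j+s}\in I_j$.

If the $v_j$ were all proportional, they would cut out a rational hyperplane of $T$ on which $\lambda_0$ has rank one. This contradicts Lemma~\ref{scat}. Hence $I_j=(v_j,v_{j+s})$, and the $v_j$ are coordinates on $T$. The rational vectors are the $(\alpha,\alpha^\e,\dots,\alpha^{\e^{m-1}})$ with $\alpha\in\F_q$. Computing cofactors gives $\gamma_0\doteq\prod_{l\neq0,s}v_l\notin I_0$. By Lemma~\ref{sing}, $\kappa\in(v_j,v_{j+s})^2$ for all $j$.

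Consider the Laurent polynomial
$$h=\Big(\kappa\Big/\prod_jv_j\Big)^{\e-1}.$$
By Lemma~\ref{aniso} it equals $1$ at every non-zero rational vector. So its sum over these vectors is $q-1\ne0$ in $\F$. Therefore $h$ has a monomial $\prod_jv_j^{e_j}$ such that $q-1$ divides $\sum_je_j\e^j$. The exponents satisfy
$$\sum_je_j=\e-1,\qquad e_j\ge-(\e-1),\qquad e_j+e_{j+s}\ge0 .$$

The divisibility means that $e_j=\e c_j-c_{j-1}$ for some integers $c_j$, and then $\sum_jc_j=1$. Choose $j$ with $c_j$ minimal and $c_{j-1}>c_j$. If $c_j<0$, then $e_j\le-\e$, which is excluded. So exactly one $c_i$ equals $1$, and the others vanish. Thus $e_i=\e$, $e_{i+1}=-1$, and all other exponents are zero. Since $m\ge3$, the indices $i+1+s$ and $i+1-s$ are distinct, so one of them differs from $i$. This violates $e_j+e_{j+s}\ge0$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
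Extend the arc to a complete arc $\A$, and suppose that $\A$ is not a conic. By Proposition~\ref{two}, $q=\e^2$. Then $\bG^*[b]=x_1\cdot\psi(b)$, where $\psi$ is a quadratic map defined over $\F_q$. On the surface $Z$ we have $b_1=\psi(b_0)$ and $b_0=\psi^{(\e)}(b_1)$. So $\psi$ is a quadratic Cremona map, with inverse $\psi^{(\e)}$.

If $\beta$ is a proper base point of $\psi^{(\e)}$, then $\det\bG^*$ vanishes on $L_\beta$. On $L_{a_1}$ this determinant is the resultant of $f$ and $g$ in $u_0$. By \eqref{kappa}, the substitution $z_1=\lambda_1(v)$ turns it into a multiple of $\kappa$. The binary cubic $\kappa$ is irreducible over $\F_\e$, and hence over $\F_q$. So $\beta$ is not defined over $\F_q$.

A quadratic Cremona map with fewer than three proper base points has one that is defined over the ground field. Therefore $\psi$ has three non-collinear base points $e_0,e_1,e_2$, permuted cyclically by the $q$-th power map. The base points of its inverse are the $e_i^{(\e)}$. Write the points of $\PG(2,q)$ as $b=\sum_i\beta_ie_i$, where $\beta_i=\beta^{q^i}$ and $\beta\in\F_{q^3}^*$. Then, for some constants $\alpha_i$ and some $j\in\{0,1,2\}$,
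$$\psi(b)=\sum_i\alpha_i\beta_i^{-1}e_{i+j}^{(\e)}.$$

For $b\in\A$ we have $\psi(b)=b^{(\e)}$ projectively, because $\bG^*[b]$ vanishes for $x_1\in L_{b^{(\e)}}$. Hence $\beta^{(1+\e q^j)(q-1)}$ is constant on $\A$. So $\A$ lies in a coset of the subgroup of $\F_{q^3}^*/\F_q^*$ of order $\gcd(1+\e^{2j+1},\,q^2+q+1)$. This order is at most $3$ for $j=0,2$, and it is $q-\e+1$ for $j=1$. Thus $\A$ is contained in a Kestenband arc.
\end{proof}

\section{Complete Arcs and Characteristic Polynomials}\label{sec:chi}

In this section we derive two consequences of Theorem~\ref{main}. The first is immediate, since $\sqrt q+1\le q/500$ when $q\ge501^2$.

\begin{corollary}
Let $q$ be odd. The following hold.
\begin{enumerate}
\item If $q$ is not a square, then every complete arc other than a conic has fewer than $0.998\,q+2$ points.
\item If $q\ge501^2$ is a square, then $m'(2,q)=q-\sqrt q+1$, and this size is attained only by Kestenband arcs. Every smaller complete arc has fewer than $0.998\,q+2$ points.
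\end{enumerate}
\end{corollary}

Recall that the higher-weight Dowling lattice $\mathscr H_i(n;q)$ consists of the subspaces of $\F_q^n$ spanned by vectors of Hamming weight at most $i$. By the critical theorem of Crapo and Rota~\cite{crapo}, the value $\chi(\mathscr H_i(n;q);q^r)$ of its characteristic polynomial counts the $r\times n$ matrices in which any $i$ columns are independent.

\begin{corollary}
Let $q$ be odd and $q+2-q/500\le n\le q+1$. If $q$ is a square, assume also that $n>q-\sqrt q+1$. Then
$$\chi\big(\mathscr H_3(n;q);q^3\big)=(q^5-q^2)\,(q-1)^n\,\frac{(q+1)!}{(q+1-n)!}.$$
\end{corollary}
\begin{proof}
The left side is $(q-1)^n$ times the number of ordered arcs of size $n$. By Theorem~\ref{main}, each such arc lies on exactly one of the $q^5-q^2$ non-singular conics.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ball} S.~Ball. On sets of vectors of a finite vector space in which every subset of basis size is a basis. \emph{J. Eur. Math. Soc.} 14 (2012).
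\bibitem{BL} S.~Ball and M.~Lavrauw. Planar arcs. \emph{J. Combin. Theory Ser. A} 160 (2018).
\bibitem{BLs} S.~Ball and M.~Lavrauw. Arcs in finite projective spaces. \emph{EMS Surv. Math. Sci.} 6 (2019).
\bibitem{BlL} A.~Blokhuis and M.~Lavrauw. Scattered spaces with respect to a spread in $\PG(n,q)$. \emph{Geom. Dedicata} 81 (2000).
\bibitem{BS} E.~Boros and T.~Sz\H{o}nyi. On the sharpness of a theorem of B.~Segre. \emph{Combinatorica} 6 (1986).
\bibitem{CH} B.~Chen and J.~Huang. On the MDS conjecture in even characteristic. arXiv:2610.28208.
\bibitem{CR} G.~Cotardo and A.~Ravagnani. Rank-metric lattices. arXiv:2206.09284.
\bibitem{crapo} H.~Crapo and G.-C.~Rota. \emph{On the Foundations of Combinatorial Theory: Combinatorial Geometries}. MIT Press, 1970.
\bibitem{dowling} T.~Dowling. Codes, packings and the critical problem. In \emph{Atti del Convegno di Geometria Combinatoria e sue Applicazioni}, Perugia, 1971.
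\bibitem{fan} X.~Fan. A linear-in-$q$ range of dimensions for the MDS conjecture over $\F_q$ in odd characteristic. arXiv:2610.03740.
\bibitem{FHT} J.~Fisher, J.~Hirschfeld, and J.~Thas. Complete arcs in planes of square order. \emph{Ann. Discrete Math.} 30 (1986).
\bibitem{HK} J.~Hirschfeld and G.~Korchm\'aros. On the embedding of an arc into a conic in a finite plane. \emph{Finite Fields Appl.} 2 (1996).
\bibitem{kest} B.~Kestenband. Unital intersections in finite projective planes. \emph{Geom. Dedicata} 11 (1981).
\bibitem{segre55} B.~Segre. Curve razionali normali e $k$-archi negli spazi finiti. \emph{Ann. Mat. Pura Appl.} 39 (1955).
\bibitem{segre67} B.~Segre. Introduction to Galois geometries. \emph{Atti Accad. Naz. Lincei Mem.} 8 (1967).
\bibitem{sheekey} J.~Sheekey. A new family of linear maximum rank distance codes. \emph{Adv. Math. Commun.} 10 (2016).
\bibitem{SV} K.-O.~St\"ohr and J.~F.~Voloch. Weierstrass points and curves over finite fields. \emph{Proc. London Math. Soc.} 52 (1986).
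\bibitem{vol87} J.~F.~Voloch. On the completeness of certain plane arcs. \emph{European J. Combin.} 8 (1987).
\bibitem{vol90} J.~F.~Voloch. Arcs in projective planes over prime fields. \emph{J. Geom.} 38 (1990).
\bibitem{vol91} J.~F.~Voloch. Complete arcs in Galois planes of non-square order. In \emph{Advances in Finite Geometries and Designs}, Oxford Univ. Press, 1991.
\end{thebibliography}
\end{document}
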